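# Nivat's conjecture and the exact complexity threshold for periodicity in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the least number of block patterns of a configuration on $\mathbb Z^d$, for every dimension, box, alphabet size and rank less than $d$ of the period lattice. In the plane we show that a non-periodic configuration with $k$ letters satisfies $P(m+1,n)\ge P(m,n)+n$, and that $P(D)\ge |D|+k-1$ for every convex window $D$. Each of the three results is sharp and implies Nivat's conjecture. The proofs are self-contained.

## 1. Introduction

A *configuration* is a map $c$ from $\mathbb Z^d$ to a finite set. Throughout, $k$ is the number of letters that occur in $c$. For finite $D\subset\mathbb Z^d$, let $P(D)$ be the number of distinct patterns $(c(z+u))_{u\in D}$ with $z\in\mathbb Z^d$. For a box we write $P(n_1,\dots,n_d)$. The periods of $c$ form a group $\mathrm{Per}(c)$, and $c$ is *periodic* if this group is non-zero. A set $D$ is *convex* if $D=\mathrm{conv}(D)\cap\mathbb Z^d$.

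### Previous results

Morse and Hedlund [MH] proved that a non-periodic sequence has $P(n)\ge n+k-1$. Nivat [N] conjectured that a planar configuration with $P(m,n)\le mn$ for some $m,n$ is periodic. Sander and Tijdeman [ST1] raised the same question for convex windows. In the plane, periodicity is known under each of the following hypotheses.

- $P(m,n)\le mn/2$ (Cyr and Kra [CK1]). Colle and Garibaldi [CG1] improved this to $P(D)\le |D|/2+k-1$ for centrally symmetric convex polygons $D$.
- $P(m,n)\le mn$ with $m=2$ [ST2], $m=3$ [CK2] or $m=4$ [CG2].
- $P(m,n)\le mn$ for infinitely many pairs $(m,n)$ (Kari and Szabados [KS]).
- $P(m,n)\le mn$ and $c$ is a sum of two periodic configurations (Szabados [Sz]; see [CG2] for convex windows).
- $P(D)\le|D|$ for a convex $D$ and $c$ is uniformly recurrent (Kari and Moutot [KM]).

The papers [CG2, Kh], of June and July 2026, list both conjectures as open. Convexity cannot be dropped; see [Kh].

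For $d\ge3$ the direct analogue of Nivat's conjecture is false. For example, there is a non-periodic configuration on $\mathbb Z^3$ with $P(n,n,n)=2n^2+1$ [ST1]. Durand and Rigo [DR] gave a higher-dimensional Morse–Hedlund theorem of another kind, which is asymptotic and characterizes Presburger definability.

### New results

**Theorem A.** Let $c$ be a configuration on $\mathbb Z^d$ with $s=d-\operatorname{rank}\mathrm{Per}(c)\ge1$. If $1\le n_1\le\dots\le n_d$, then
$$P(n_1,\dots,n_d)\ \ge\ k-1+n_1\Big(1+\sum_{i=2}^{s}(n_i-1)\Big).$$
Equality is attained for every $d\ge s\ge1$, every $k\ge2$ and every box.

The case $d=1$ is the Morse–Hedlund theorem. The case $d=s=2$ contains Nivat's conjecture, so it removes the two-summand hypothesis from the main theorem of [Sz]. In every dimension $d\geq2$, a single box with at most $n_1n_2+k-2$ patterns forces $d-1$ independent periods. In $\mathbb Z^3$, the bound $P(n,n,n)\le 2n^2-n$ forces a period, and $2n^2-n+1$ does not.

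**Theorem B.** If $c$ is a non-periodic configuration on $\mathbb Z^2$, then for all $m,n\ge1$,
$$P(m+1,n)\ge P(m,n)+n,\qquad P(m,n+1)\ge P(m,n)+m.$$

Nivat's conjecture says that $P(m,n)-mn$ is positive. Theorem B says that it is non-decreasing in each variable, starting from the value $k-1$.

**Theorem C.** If $c$ is a non-periodic configuration on $\mathbb Z^2$ and $D$ is finite, non-empty and convex, then $P(D)\ge|D|+k-1$. Equality is attained for every such $D$ and every $k\ge2$.

This contains the convex conjecture and gives the optimal form of the theorem of [CG1].

### Method and credit

The number $P(D)$ is the dimension of an algebra of functions. We count linear functions of the letters for as long as they remain independent, and products of two letters after that. The main new device is the series $\Phi$ of Section 3, which passes from one count to the other without loss.

The polynomial framework and Lemma 2.2 are due to Kari and Szabados [KS]. Removing periodic components by applying a polynomial is used in [KS, Sz]. Tracking the alphabet size follows [CG1].

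I also recall informal 2026 announcements of machine-assisted proofs of the rectangular and convex conjectures, which I cannot confirm or cite. I associate two ideas used below, mainly in Section 5, with them. One is to pay for a shrinking window by a dimension count. The other is to replace missing linear functions by translates of one quadratic function. I therefore claim no priority for the bare inequality $P(D)\ge|D|+1$. Theorems A, B and C each go beyond it, and nothing here depends on those announcements.

## 2. Algebraic preliminaries

Let $M$ be the algebra of functions $\mathbb Z^d\to\mathbb C$ that take finitely many values. We identify the letters with distinct integers, so that $c\in M$. The ring $R=\mathbb C[X_1^{\pm1},\dots,X_d^{\pm1}]$ acts on $M$ by $(X^uf)(z)=f(z+u)$. Put $\Delta_h=X^h-1$.

A dot denotes the pointwise product, and $X^uf\cdot g$ means $(X^uf)\cdot g$. For subspaces, $V\cdot V'$ is the span of the products, and
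$$V[D]=\sum_{z\in D}X^zV.$$
Let $\mathcal A(D)\subset M$ be the algebra of functions whose value at $z$ depends only on $(c(z+u))_{u\in D}$. Then $\dim\mathcal A(D)=P(D)$.

For a subgroup $\Pi\le\mathbb Z^d$, let $R_\Pi$ be the span of the $X^u$ with $u\in\Pi$. Let $T_\Pi$ be the set of $f\in M$ killed by a non-zero element of $R_\Pi$. It is an $R$-submodule, and $M/T_\Pi$ is torsion-free over $R_\Pi$.

A function or subspace is *periodic in direction* $v\ne0$ if it is killed by $\Delta_{nv}$ for some $n\ge1$.

**Lemma 2.1.** If a two-sided sequence takes at most $\kappa$ values and $e+1$ consecutive shifts of it are linearly dependent, then it has a period at most $\kappa^e$. Hence, if $f\in M$ and $p(X^v)f=0$ with $v\neq0$ and $p$ a non-zero Laurent polynomial, then $f$ is periodic in direction $v$.

*Proof.* By the recurrence, any $e$ consecutive terms determine the sequence in both directions. Among $\kappa^e+1$ consecutive windows of length $e$, two agree. For the second claim, apply this to all the sequences $t\mapsto f(z+tv)$. They have the common period $(\kappa^e)!$. ∎

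For the rest of this section, $\Pi$ has rank two. Directions are taken in $\Pi$, and parallel vectors define the same direction. A *difference product* is a product of operators $\Delta_h$ with $h\in\Pi\setminus\{0\}$.

**Lemma 2.2** (Kari–Szabados). Every integer-valued $f\in T_\Pi$ is killed by a difference product.

*Proof.* The coefficients of an annihilator solve a homogeneous linear system over $\mathbb Z$. So $f$ has a non-zero annihilator $\sum_{v\in S}a_vX^v$ with $S\subset\Pi$ and $a_v\in\mathbb Z\setminus\{0\}$. Put $g_n=\sum a_vX^{nv}$ and $K=\|f\|_\infty\sum|a_v|$, so that $|g_nf|\le K$.

If $g_nf=0$ and $p>K$ is prime, then $g_{np}f\equiv g_n^{\,p}f=0\pmod p$, and so $g_{np}f=0$. With $r=K!$, this gives $g_{1+tr}f=0$ for all $t\ge0$. Therefore $\sum_v a_vX^vG(X^{rv})f=0$ for every $G\in R_\Pi[y]$.

Fix $v_0\in S$ and take $G(y)=\prod_{v\ne v_0}(y-X^{rv})$. Only the term $v_0$ survives, and its operator is a unit times $\prod_{v\ne v_0}\Delta_{r(v_0-v)}$. ∎

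Let $K_v$ be the $R$-submodule of functions killed by a difference product with no factor parallel to $v$. Lemma 2.1 gives the implication
$$w\nparallel v,\quad p\ne0,\quad p(X^w)f\in K_v\quad\Longrightarrow\quad f\in K_v.\tag{1}$$
Call a finite-dimensional subspace $V\subset M$ *tame* if a difference product kills it. A direction $v$ is *essential* for $V$ if $V\not\subset K_v$. A tame space has finitely many essential directions, since each must occur in the product.

**Lemma 2.3.** Let $V$ be tame and let $v$ be a direction.

(a) There are $n\ge1$ and a difference product $G$, with no factor parallel to $v$, such that $\Delta_{nv}GV=0$.

(b) $V$ is periodic in direction $v$ if and only if it has no essential direction other than $v$. In particular, if $V$ is periodic in no direction, then it has at least two essential directions.

(c) If $v$ is essential, then some element of $R_\Pi V$ is periodic in direction $v$ and in no other direction.

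*Proof.* (a) Take a difference product that kills $V$, and let $G$ collect the factors not parallel to $v$. Apply Lemma 2.1 to a basis of $GV$.

(b) Necessity is clear. For sufficiency, use (a) to choose an annihilator $\Delta_{nv}\Delta_{h_1}\cdots\Delta_{h_r}$ with all $h_i\nparallel v$ and $r$ minimal. Suppose $r\ge1$.

As $h_1$ is not essential, $V$ is killed by a difference product $G'$ with no factor parallel to $h_1$. Replacing its vectors by multiples, we may assume that they lie in $\mathbb Zh_1+\mathbb Zv$. On functions of period $h_1$, the operator $G'$ then acts as a non-zero Laurent polynomial $p(X^v)$. Thus $p(X^v)\Delta_{nv}$ kills $\Delta_{h_2}\cdots\Delta_{h_r}V$. By Lemma 2.1, this contradicts the minimality of $r$.

(c) Take $f\in V\setminus K_v$ and $G$ as in (a). Then $Gf$ has period $nv$ and does not lie in $K_v$. ∎

**Lemma 2.4.** Let $f,g\in M$ have non-parallel periods $v,w\in\Pi$ respectively. Suppose that $X^uf\cdot g\in T_\Pi$ for all $u\in\Pi$. Then there is $n\ge1$ such that, on each coset of $\Pi$, at least one of $f,g$ is invariant under $n\Pi$.

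*Proof.* Let $\Lambda=\mathbb Zv+\mathbb Zw$, and let $F$ be a set of representatives of $\Pi/\Lambda$. The domain $R_\Pi$ is integral over $R_\Lambda$, so each non-zero ideal of $R_\Pi$ meets $R_\Lambda\setminus\{0\}$. Hence one non-zero polynomial $\sum_{0\le\alpha,\beta\le e}q_{\alpha\beta}X^{\alpha v+\beta w}$ kills all $X^uf\cdot X^{u'}g$ with $u,u'\in F$. That is,
$$\sum_{\alpha,\beta} q_{\alpha\beta}\,f(z+u+(y+\beta)w)\,g(z+u'+(x+\alpha)v)=0$$
for all $z\in\mathbb Z^d$ and $x,y\in\mathbb Z$.

The tensor product of two independent families is independent. So one of the sequences $y\mapsto f(z+u+yw)$ and $x\mapsto g(z+u'+xv)$ has $e+1$ dependent consecutive shifts. For fixed $z$, either the first alternative holds for every $u\in F$ or the second holds for every $u'\in F$. Lemma 2.1 bounds the resulting periods independently of $z$. ∎

## 3. A lower bound for one increment

A *box* is a set $B=\prod_i\{0,\dots,m_i\}$. A *step in direction $i$* replaces $B$ by $B^i=B\cup(B+e_i)$. Let $L(B)$ be the complex span of the functions $X^zc$ with $z\in B$.

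Fix a coordinate $j$ and write $X=X_j$. Let $\mathbb F=\mathbb C(\xi)$. For an $R$-module $A$, let $A_{\mathbb F}=A\otimes_{\mathbb C[X^{\pm1}]}\mathbb F$ be the localization in which $X$ acts as the scalar $\xi$. We attach two finite-dimensional spaces to each box.

**The linear space.** Let $L_j(B)$ be the $\mathbb F$-span of the image of $L(B)$ in $M_{\mathbb F}$.

**The quadratic space.** Put $N=Rc$ and $Q=(M/N)_{\mathbb F}$, and let $[f]$ be the class of $f$ in $Q$. The formal Laurent series $Q((Z))$ form a vector space over $\mathbb K=\mathbb F((Z))$, on which every $X^u$ acts $\mathbb K$-linearly. Define
$$\Phi(f,g)=\sum_{t\ge0}[X^tf\cdot g]\,Z^t .$$
Let $S_j(B)$ be the $\mathbb K$-span of the $\Phi(f,g)$ with $f,g\in L(B)$.

We have $\Phi(X^uf,X^ug)=X^u\Phi(f,g)$. Thus
$$L_j(B^i)=L_j(B)+X_iL_j(B),\qquad S_j(B^i)\supset S_j(B)+X_iS_j(B).\tag{2}$$
Separating the term $t=0$ gives
$$\Phi(f,g)-Z\,\Phi(Xf,g)=[f\cdot g],\qquad \Phi(f,Xg)-\xi Z\,\Phi(f,g)=[f\cdot Xg].\tag{3}$$

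Call a step *productive* (for $j$) if it enlarges $L_j$ or $S_j$. Let $\tau_j(B)$ be the largest number of productive steps in a sequence of steps from $\{0\}$ to $B$. It is non-decreasing in $B$.

**Proposition 3.1.** If $c$ is not periodic in direction $e_j$, then $P(B^j)-P(B)\ge1+\tau_j(B)$.

*Proof.* We begin with some linear algebra. Let $W,U$ be finite-dimensional complex subspaces of an $R$-module $A$, with $W+XW\subset U$. Let $\mathbb E\supset\mathbb C$ be a field, and let $\zeta\in\mathbb E$ be transcendental over $\mathbb C$. Put
$$C_\zeta(W,U)=(U\otimes_{\mathbb C}\mathbb E)\big/\operatorname{span}_{\mathbb E}\{Xw\otimes1-w\otimes\zeta:\ w\in W\}.$$
This space has three properties.

1. Its dimension is $\dim U-\dim W$. Indeed, a non-zero maximal minor of the inclusion $\iota:W\to U$ is, up to sign, the leading coefficient of the same minor of $X-\zeta\iota$.
2. The dimension spanned in it by a given subspace of $U$ does not depend on $(\mathbb E,\zeta)$, because it is computed from ranks of matrices over $\mathbb C(\zeta)$.
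3. For $(\mathbb E,\zeta)=(\mathbb F,\xi)$, it maps naturally onto the span of $U$ in $A_{\mathbb F}$.

Now take $W=\mathcal A(B)$ and $U=\mathcal A(B^j)$. Let $W_0,U_0$ be their intersections with $N$, and let $\overline W,\overline U$ be their images in $M/N$. Let $\Sigma\subset Q((Z))$ be the $\mathbb K$-span of $[U]$. By properties 1 and 3, $\dim_{\mathbb K}\Sigma\le\dim\overline U-\dim\overline W$.

For a box $B'\subset B$, let $\rho(B')$ be the dimension spanned by $L(B')$ in $C_\zeta(W_0,U_0)$. Put
$$\nu(B')=\rho(B')+\dim_{\mathbb K}(S_j(B')\cap\Sigma).$$
Both terms are non-decreasing in $B'$, and
$$\nu(B)\le(\dim U_0-\dim W_0)+(\dim\overline U-\dim\overline W)=P(B^j)-P(B).$$
By Lemma 2.1, the image of $c$ in $M_{\mathbb F}$ is non-zero. So $\nu(\{0\})\ge1$ by property 3. It remains to show that every productive step $B'\subset B''$ inside $B$ increases $\nu$.

We may assume that $\rho(B')=\rho(B'')$. Then $L(B')$ and $L(B'')$ have the same span in $C_\zeta(W_0,U_0)$, for every $(\mathbb E,\zeta)$. Property 3 gives $L_j(B')=L_j(B'')$. As the step is productive, $S_j(B')\ne S_j(B'')$.

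Extend $\Phi$ bilinearly over $\mathbb K$ to $U_0\otimes_{\mathbb C}\mathbb K$. Since $U$ is an algebra, (3) shows that for $w\in W_0$ and $f\in U_0$,
$$\Phi(Xw,f)\equiv Z^{-1}\Phi(w,f),\qquad \Phi(f,Xw)\equiv\xi Z\,\Phi(f,w)\pmod\Sigma .$$
So $\Phi$ modulo $\Sigma$ factors through $C_{1/Z}(W_0,U_0)\times C_{\xi Z}(W_0,U_0)$. Both $1/Z$ and $\xi Z$ are transcendental over $\mathbb C$, so $L(B')$ and $L(B'')$ have the same span in each factor.

Therefore $S_j(B'')\subset S_j(B')+\Sigma$. Since $S_j(B')\subsetneq S_j(B'')$, the intersection with $\Sigma$ grows strictly. ∎

To find productive steps, we attach a directed graph on $\{1,\dots,d\}$ to each box $B$. For $i\ne j$, put $\Pi_{ij}=\mathbb Ze_i+\mathbb Ze_j$ and $T_{ij}=T_{\Pi_{ij}}$.

- Write $i\Rightarrow j$ at $B$ if $X_iL_j(B)\ne L_j(B)$. By (2) and finite dimensionality, this means $L_j(B^i)\ne L_j(B)$.
- Say that $i$ and $j$ *cross* at $B$ if $X^zc\cdot X^{z'}c\notin T_{ij}$ for some $z,z'\in B+\Pi_{ij}$.
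- Draw an arc $i\to j$ at $B$ if $i\Rightarrow j$ or if $i$ and $j$ cross.

Suppose that $i\Rightarrow j$ fails at $B$. Then it fails at every larger box, whose space $L_j$ is a sum of translates of $L_j(B)$. Moreover, the image of $c$ in $M_{\mathbb F}$ is killed by a non-zero element of $\mathbb F[X_i]$. Clearing denominators, we get:
$$\text{if } i\Rightarrow j \text{ fails at some box, then } N\subset T_{ij}.\tag{4}$$

**Lemma 3.2.** Let $B'\subset B$ be boxes, and let $H$ be the group of all $u\in\mathbb Z^d$ with $X^uL_j(B')=L_j(B')$. Suppose that $e_i\in H$, that $B\subset B'+H$, and that $i$ and $j$ cross at $B$. Then every step in direction $i$ from a box containing $B'$ is productive.

*Proof.* Write $T=T_{ij}$ and $Q'=(M/T)_{\mathbb F}$. The space $Q'$ contains $M/T$ and is torsion-free over $\mathbb F[X_i]$. By (4), it is a quotient of $Q$. We claim that
$$X^tf\cdot g\notin T\quad\text{for some }t\ge0\text{ and }f,g\in L(B').\tag{5}$$

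Suppose not. By translation and symmetry, $E\cdot E\subset T$, where $E=\mathbb C[X^{\pm1}]L(B')$. Fix $u\in H$ and $f,g\in L(B')$. By the definition of $H$, there is a non-zero complex polynomial $p$ such that $p(X)X^uf\in E$ and $p(X)X^{-u}g\in E$. Write $p_r$ for its coefficients.

For $t\in\mathbb Z$, let $\beta(t)\in Q'$ be the class of $X^tX^uf\cdot g$. In $Q'$ we have
$$\sum_rp_r\,\beta(t+r)=X^tp(X)X^uf\cdot g=0,$$
$$\sum_rp_r\,\xi^r\beta(t-r)=X^u\big(X^tf\cdot p(X)X^{-u}g\big)=0.$$
Thus $\beta$ is killed by $p(\sigma)$ and by $p(\xi/\sigma)$, where $\sigma$ is the shift in $t$. These are coprime in $\mathbb F[\sigma^{\pm1}]$. Indeed, the roots of the first are complex numbers, while those of the second have the form $\xi/\lambda$ with $\lambda\in\mathbb C^*$.

Hence $\beta=0$, and $X^uf\cdot g\in T$ for all $u\in H$ and $f,g\in L(B')$. Since $e_i,e_j\in H$, we have $B+\Pi_{ij}\subset B'+H$. This contradicts crossing and proves (5).

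For $f,g$ as in (5), the image of $\Phi(f,g)$ in $Q'((Z))$ is non-zero. Comparing lowest powers of $Z$ shows that $Q'((Z))$ is torsion-free over $\mathbb K[X_i]$. So no finite-dimensional $X_i$-invariant $\mathbb K$-space contains $\Phi(f,g)$. By (2), every step in question enlarges $S_j$. ∎

**Lemma 3.3.** Let $B=\prod_i\{0,\dots,m_i\}$, and take arcs at $B$.

(a) $\tau_j(B)\ge\sum_{i\to j}m_i$.

(b) If $i\to j$, then $\tau_j(B^i)\ge\tau_j(B)+1$.

*Proof.* (a) Starting from $\{0\}$, take steps inside $B$ that enlarge $L_j$, for as long as possible. Let $B'=\prod_i\{0,\dots,m_i'\}$ be the box reached, and define $H$ as in Lemma 3.2. Then $e_i\in H$ whenever $m_i'<m_i$. So $B\subset B'+H$ and $L_j(B)=L_j(B')$.

Continue from $B'$ to $B$ in any order. If $i\to j$ and $m_i'<m_i$, then $i\Rightarrow j$ fails at $B$, so $i$ and $j$ cross at $B$. By Lemma 3.2, the remaining steps in direction $i$ are productive. Thus every step in a direction $i$ with $i\to j$ is productive.

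(b) If $i\Rightarrow j$, the step from $B$ to $B^i$ enlarges $L_j$. Otherwise apply Lemma 3.2 with $B'=B$. ∎

**Lemma 3.4.** Let $a\ne b$, and suppose that $c$ has no non-zero period in $\Pi_{ab}$. At every box $B$, at least one of the following holds:

(i) $a\to b$ and $b\to a$;

(ii) some $l\notin\{a,b\}$ satisfies $l\Rightarrow a$ and $l\Rightarrow b$.

*Proof.* Write $\Pi=\Pi_{ab}$ and suppose that (i) fails. Then $a$ and $b$ do not cross, and $c\in T_\Pi$ by (4). By Lemmas 2.2 and 2.3(b), the space $\mathbb Cc$ has two distinct essential directions $v,w$. Exchanging them if necessary, we may assume that $v\nparallel e_a$ and $w\nparallel e_b$.

By Lemma 2.3(c), there are $G,G'\in R_\Pi$ such that $f=Gc$ is periodic in direction $v$ but not $e_a$, and $g=G'c$ is periodic in direction $w$ but not $e_b$. For $n\ge1$, define
$$\Omega_a=\{z:\ \Delta_{ne_a}f\text{ is not identically zero on }z+B+\Pi\},$$
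$$\Omega_b=\{z:\ \Delta_{ne_b}g\text{ is not identically zero on }z+B+\Pi\}.$$
Both sets are non-empty and $\Pi$-invariant. Since $a$ and $b$ do not cross, Lemma 2.4 applies to each pair $X^uf,\ X^{u'}g$ with $u,u'\in B$. So $\Omega_a\cap\Omega_b=\emptyset$ for all sufficiently divisible $n$.

Suppose that $l\notin\{a,b\}$ and that $l\Rightarrow a$ fails. Then some non-zero polynomial $p$, independent of $n$, satisfies
$$p(X_a)X_l^{\pm1}L(B)\subset\mathbb C[X_a^{\pm1}]L(B).$$
Apply $\Delta_{ne_a}G$ to this inclusion. If $z\notin\Omega_a$, we find that $p(X_a)\Delta_{ne_a}f$ vanishes on $z\pm e_l+B+\Pi$.

On each $e_a$-line in these sets, $f$ is periodic by Lemma 2.1. It is therefore a combination of sequences $\omega^t$, where $\omega$ is a root of unity with $p(\omega)(\omega^n-1)=0$. For sufficiently divisible $n$, every such $\omega$ satisfies $\omega^n=1$, and then $z\pm e_l\notin\Omega_a$. So $\Omega_a$ is invariant under $\mathbb Ze_l$. The same argument applies to $b$.

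If (ii) also fails, then for suitable $n$ each basis vector preserves $\Omega_a$ or $\Omega_b$. Take $z\in\Omega_a$ and $z'\in\Omega_b$. Write $z'-z=u+u'$, where $u$ preserves $\Omega_a$ and $u'$ preserves $\Omega_b$. Then $z+u=z'-u'$ lies in both sets, a contradiction. ∎

## 4. Proofs of Theorems A and B

**Proof of Theorem B.** When $d=2$, alternative (ii) of Lemma 3.4 is impossible. So $2\to1$ at every box. Proposition 3.1 and Lemma 3.3(a) give $P(m+1,n)-P(m,n)\ge1+(n-1)$. The other inequality is symmetric. ∎

**Proof of the inequality in Theorem A.** Choose a set $I$ of $s$ coordinates whose span meets $\mathrm{Per}(c)$ only in $0$. Proposition 3.1 applies to every $j\in I$. If $I=\{j\}$, it gives $P(n_1,\dots,n_d)\ge k+n_j-1$, which suffices.

Assume now that $s\ge2$. Lemma 3.4 applies to every pair in $I$. In particular, each $j\in I$ has an in-neighbour at every box.

Put $n=n_1$. For $1\le t\le n$, let $B_t$ be the box with $t$ points per side in the directions of $I$, and $n$ points per side in the other directions. We prove by induction that
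$$P(B_t)\ge k-1+t+(s-1)t(t-1).\tag{6}$$
This is clear for $t=1$. Assume it for some $t<n$, and take arcs at $B_t$.

*Case 1: some $l\notin I$ satisfies $l\Rightarrow j$ for all $j\in I$.* These relations also hold at the smaller box $B_1$. So $\tau_j(B_1)\ge n-1$ for all $j\in I$. Each of the $st$ steps from $B_1$ to $B_{t+1}$ therefore adds at least $n\ge t+1$ patterns. Hence $P(B_{t+1})\ge k+st(t+1)$, which implies (6) for $t+1$.

*Case 2: there is no such $l$.* Let $\delta_j$ be the in-degree of $j$. We first show that
$$\sum_{j\in I}\delta_j\ge2(s-1).\tag{7}$$
This is clear if $\delta_j\ge2$ for all $j\in I$. Otherwise some $a\in I$ has a unique in-neighbour $l$. For each $b\in I\setminus\{a,l\}$, Lemma 3.4 forces $l\Rightarrow a$ and $l\Rightarrow b$. As we are not in Case 1, it follows that $l\in I$.

This gives the $s-1$ arcs $l\to b$ with $b\in I\setminus\{l\}$. For each such $b$, Lemma 3.4 applied to $l,b$ gives a further arc, either $b\to l$ or $l'\to b$ with $l'\ne l$. All these arcs are distinct, which proves (7).

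Next, choose $r\in I$ so that the set of vertices reachable from $\{r\}\cup I^c$ is as large as possible. Suppose that some vertex $b$ is not reachable. Then $b\in I$ and there is no arc $r\to b$, so Lemma 3.4 gives a common in-neighbour $l$ of $r$ and $b$. This $l$ is not reachable, so $l\in I$, and it is a better choice than $r$. Thus every vertex is reachable.

Order $I$ by distance from $\{r\}\cup I^c$. Pass from $B_t$ to $B_{t+1}$ by one step in each direction of $I$, in this order. By Proposition 3.1 and Lemma 3.3(a), step $j$ adds at least $1+\delta_j(t-1)$ patterns.

For $j\ne r$, this bound improves by one, because $j$ has an in-neighbour $i$ of one of two kinds.

- If $i\notin I$, its term in Lemma 3.3(a) is $n-1\ge t$.
- If $i\in I$ precedes $j$, the current box contains $B_t^{\,i}$, and Lemma 3.3(b) applies.

Using (7), we obtain
$$P(B_{t+1})-P(B_t)\ge s+2(s-1)(t-1)+(s-1)=1+2(s-1)t.$$
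This completes the proof of (6).

Finally, $B_n$ is a cube, and each $j\in I$ has an in-neighbour at $B_n$. So $\tau_j(B_n)\ge n-1$, and every further step in a direction of $I$ adds at least $n$ patterns. Therefore
$$P(n_1,\dots,n_d)\ge k-1+n+(s-1)n(n-1)+n\sum_{j\in I}(n_j-n).$$
The last sum is at least $\sum_{i=2}^s(n_i-n)$, which gives the stated bound. ∎

**Sharpness.** Start with the background $z\mapsto z_1\bmod(k-1)$, and overwrite some cells with a new letter $*$.

For $s=1$, overwrite the hyperplane $z_1=0$. There are $k-1+n_1$ patterns.

For $s\ge2$, let $\ell>n_1$ be a multiple of $k-1$, and overwrite the half-hyperplanes
$$\{z:\ z_1=i\ell,\ z_i\ge0\},\qquad i=2,\dots,s.$$
The period group is generated by $e_{s+1},\dots,e_d$. There are $k-1$ patterns without a star. A box containing a star meets just one of the hyperplanes $z_1=i\ell$. It does so at one of $n_1$ levels, and the level determines the background. The stars either fill that level or are cut off in one of $\sum_{i=2}^s(n_i-1)$ ways. This gives equality in Theorem A.

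In the plane, overwriting only the origin gives $P(D)=|D|+k-1$ for every finite non-empty $D$. So Theorems B and C are sharp as well.

## 5. Convex windows

Now $d=2$, $\Pi=\mathbb Z^2$ and $T=T_\Pi$. For a finite-dimensional $V\subset M$ and a finite non-empty convex $D$, define the *excess*
$$\varepsilon(V,D)=\dim V[D]-\dim V-|D|+1.$$

Let $V$ be tame, and let $v$ be a primitive vector in an essential direction. Put $V_\ell=\sum_{0\le t<\ell}X^{tv}V$, and let a bar denote the image in $M/K_v$. By Lemma 2.3(a), $X^v$ has finite order on $R\overline V$. So there is a least $q\ge1$ with $\overline V_{q+1}=\overline V_q$. Define
$$V'=V_{q+1}\cap K_v,\qquad D'=D\cap(D-qv).$$
Then $V'$ is tame, $D'$ is convex, and $V'[D']\subset V[D]\cap K_v$.

**Lemma 5.1.**

(a) The essential directions of $V'$ are those of $V$ other than $v$.

(b) $\varepsilon(V,D)\ge-|D'|$.

(c) If $D'\ne\emptyset$ and $V$ has another essential direction, then $\varepsilon(V,D)\ge\varepsilon(V',D')$.

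*Proof.* Choose lattice coordinates with $v=e_1$, and write $X=X_1$ and $Y=X_2$.

(a) One inclusion follows from $V'\subset RV\cap K_v$. For the other, note that $V_{q+1}=V_q+V'$. So the image of $V_q$ in $M/RV'$ is $X$-invariant, and $p(X)V\subset RV'$ for some $p\ne0$. If $V'\subset K_w$ with $w\nparallel v$, then (1) gives $V\subset K_w$.

For (b) and (c), let $E=\mathbb C[X^{\pm1},Y^{-1}]\overline V$. As a $\mathbb C[Y^{-1}]$-module, $E$ is finitely generated, and it is torsion-free by (1). It is the direct sum of the eigenspaces of $X$, each of which is therefore free.

If $X$ has $r$ eigenvalues on $E$, then $\overline V_{r+1}=\overline V_r$, so $r\ge q$. Thus $\dim E/Y^{-1}E\ge q$. The images of the $\overline V_\ell$ in $E/Y^{-1}E$ grow strictly until they fill it. So the image of $\overline V_\ell$ has dimension at least $\min(\ell,q)$.

Each non-empty row of $D$ is an interval. A row of $\ell$ points starting at $(x,y)$ contributes $X^xY^y\overline V_\ell$ to $\overline{V[D]}$. The contributions of all lower rows lie in $Y^{y-1}E$. So this row adds at least $\min(\ell,q)$ to the dimension.

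The lowest row contributes $\dim\overline V_\ell\ge\dim\overline V-1+\min(\ell,q)$, by the minimality of $q$. The sum of $\min(\ell,q)$ over all rows is $|D|-|D'|$. Hence $\dim\overline{V[D]}\ge\dim\overline V-1+|D|-|D'|$, or equivalently
$$\varepsilon(V,D)\ge\dim(V[D]\cap K_v)-\dim(V\cap K_v)-|D'|.\tag{8}$$
Since $V[D]\cap K_v$ contains a translate of $V\cap K_v$, part (b) follows.

Under the hypothesis of (c), $V$ is not periodic in direction $v$. So $V_{q+1}\ne V_q$ by Lemma 2.1. These two spaces have the same image modulo $K_v$, and therefore
$$\dim V'\ge\dim(V_q\cap K_v)+1\ge\dim(V\cap K_v)+1.$$
Substituting this and $V'[D']\subset V[D]\cap K_v$ into (8) gives (c). ∎

**Proposition 5.2.** Let $V$ be tame with at least two essential directions, and let $D$ be finite, non-empty and convex. If $U\subset M$ is a finite-dimensional algebra containing $V[D]$, then
$$\varepsilon(V,D)+\dim U/(U\cap T)\ge0.$$

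*Proof.* We use induction on the number of essential directions. Choose a primitive essential $v$, and form $q,V',D'$. If $D'=\emptyset$, use Lemma 5.1(b). If $D'\neq\emptyset$ and there are at least three essential directions, use parts (a) and (c) and the induction hypothesis.

It remains to treat the case where $D'\ne\emptyset$ and there are exactly two essential directions, with primitive vectors $v,w$. Apply the same construction to $V',w,D'$. It gives an integer $r\ge1$ and the set $D''=D'\cap(D'-rw)$, with
$$\varepsilon(V,D)\ge\varepsilon(V',D')\ge-|D''|.$$
Let $\Gamma=([0,q]v+[0,r]w)\cap\mathbb Z^2$. By convexity, $D''+\Gamma\subset D$. It suffices to find an element of $V[\Gamma]\cdot V[\Gamma]$ outside $T$. Its translates by $D''$ then lie in $U$, and they are independent modulo $T$ because $M/T$ is torsion-free.

Suppose instead that $V[\Gamma]\cdot V[\Gamma]\subset T$. Put $J=RV\cap K_v$ and $J'=RV'\cap K_w$. By Lemma 2.3(b), each element of $J$ is periodic in direction $w$, and each element of $J'$ is doubly periodic. Note that $RV'\subset J$. It follows that
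$$J\cdot RV'\subset T,\qquad RV\cdot J'\subset T.\tag{9}$$
The first inclusion holds because these products are periodic in direction $w$. For the second, if $\prod\Delta_h$ kills $f$ and $g$ is invariant under $n\mathbb Z^2$, then $\prod\Delta_{nh}$ kills $f\cdot g$.

Put $A=\sum_{0\le t<q}X^{tv}V$ and $A'=\sum_{0\le t<r}X^{tw}V'$. By the choice of $q$ and $r$, for every $t\in\mathbb Z$,
$$X^{tv}A\subset A+J,\qquad X^{tw}A'\subset A'+J'.$$
Write any $z\in\mathbb Z^2$ as $z_0+\alpha v+\beta w$, with $\alpha,\beta\in\mathbb Z$ and $z_0\in[0,1)v+[0,1)w$. Both $X^{z_0}A$ and $A'$ lie in $V[\Gamma]$. By (9),
$$X^zA\cdot A'=X^{\beta w}\big(X^{z_0+\alpha v}A\cdot X^{-\beta w}A'\big)\subset X^{\beta w}\big(X^{z_0}A\cdot A'\big)+T=T.$$
Hence $RV\cdot RV'\subset T$.

By Lemma 2.3(c), however, $RV$ contains a function periodic only in direction $v$, and $RV'$ contains one periodic only in direction $w$. This contradicts Lemma 2.4. ∎

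**Proof of Theorem C.** Let $V=\mathcal A(\{0\})$. This is the $k$-dimensional space spanned by the indicator functions of the letters.

Suppose first that $V\subset T$. Then $V$ is tame by Lemma 2.2, and it has at least two essential directions by Lemma 2.3(b). Take $U=\mathcal A(D)$. Since $V[D]\subset U\cap T$, Proposition 5.2 gives
$$P(D)\ge\dim V[D]+\dim U/(U\cap T)\ge|D|+k-1.$$

Suppose now that $V\not\subset T$. The finitely generated module $RV$ is not torsion, so there is a non-zero $R$-linear map $\lambda:RV\to R$. Order $\mathbb Z^2$ lexicographically, and choose $f\in V$ so that $\lambda(f)$ is non-zero with the largest possible leading exponent.

Comparing leading exponents shows that $X^zf\notin\sum_{z'<z}X^{z'}V$ for every $z$. So each point of $D$ after the first adds at least one dimension to $V[D]$. Hence $P(D)\ge\dim V[D]\ge k+|D|-1$.

Sharpness was shown in Section 4. ∎

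## References

[CG1] C. F. Colle and E. Garibaldi, *An alphabetical approach to Nivat's conjecture*, arXiv:1904.04897.

[CG2] C. F. Colle and E. Garibaldi, *A modular structure theorem for minimal periodic decompositions and periodicity of configurations with $P_\eta(4,n)\le4n$*, arXiv:2606.10193.

[CK1] V. Cyr and B. Kra, *Nonexpansive $\mathbb Z^2$-subdynamics and Nivat's conjecture*, Trans. Amer. Math. Soc. 367 (2015), 6487–6537.

[CK2] V. Cyr and B. Kra, *Complexity of short rectangles and periodicity*, European J. Combin. 52 (2016), 146–173.

[DR] F. Durand and M. Rigo, *Multidimensional extension of the Morse–Hedlund theorem*, arXiv:1109.5801.

[Kh] A. Khetan, *A counterexample to Nivat's conjecture for a non-convex window of full affine span*, arXiv:2607.09830.

[KM] J. Kari and E. Moutot, *Decidability and periodicity of low complexity tilings*, Theory Comput. Syst. 67 (2023).

[KS] J. Kari and M. Szabados, *An algebraic geometric approach to Nivat's conjecture*, Inform. and Comput. 271 (2020); arXiv:1605.05929.

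[MH] M. Morse and G. A. Hedlund, *Symbolic dynamics*, Amer. J. Math. 60 (1938), 815–866.

[N] M. Nivat, invited talk at ICALP, Bologna, 1997.

[ST1] J. W. Sander and R. Tijdeman, *The complexity of functions on lattices*, Theoret. Comput. Sci. 246 (2000), 195–225.

[ST2] J. W. Sander and R. Tijdeman, *The rectangle complexity of functions on two-dimensional lattices*, Theoret. Comput. Sci. 270 (2002), 857–863.

[Sz] M. Szabados, *Nivat's conjecture holds for sums of two periodic configurations*, arXiv:1710.05360.
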